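\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\xh}{\widehat{x}}
\newcommand{\pt}{\widetilde{\pi}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rep}{rep}

\begin{document}

\title{Discrete Convex Minimization on Networks in\\ $m^{1+o(1)}\log U$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
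We show that a sum of $m$ convex functions of differences of $n \le m$
integer variables in $[-U,U]$ can be minimized exactly in randomized
$m^{1+o(1)}\log U$ time, for arbitrary real-valued functions given by
evaluation oracles. This improves on the $\Ot(mn\log U)$ bound of Ahuja,
Hochbaum and Orlin for the convex cost dual network flow problem, and it
extends to sums of $L^\natural$-convex functions with few variables each.
The algorithm keeps a log-concave density on every edge, and reweights one
density at a time under the guidance of crude dynamic approximations to
shortest paths and transshipment.
\end{abstract}

\section{Introduction}

Assigning numbers to the vertices of a graph, subject to convex costs on their
differences, is one of the basic problems of network optimization. It arises in
nonlinear electrical networks~\cite{Minty60},
project scheduling and inverse optimization~\cite{AHO03},
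Markov random fields with convex priors~\cite{Ishikawa03,KS09},
and isotonic regression~\cite{KRS15}.
Its integer form is known as the convex cost dual network flow problem, or the
convex cost tension problem:
\begin{equation}\label{eq:tension}
\min_{z \in \Z^n,\ \|z\|_\infty \le U} \quad
\sum_{v} f_v(z_v) + \sum_{(u,v)} f_{uv}(z_v - z_u).
\end{equation}
Here the functions are convex and are accessed by evaluation, and there may be
integer bounds on the variables and on their differences. We write $m$ for
the total number of variables, terms and constraints.

Polynomial time algorithms for~\eqref{eq:tension} follow from general results on
separable convex optimization~\cite{HS90,KM97}. Ahuja, Hochbaum and
Orlin~\cite{AHO03} obtained a running time of $O(nm\log(n^2/m)\log(nU))$, which
to our knowledge has not been improved by a polynomial factor for general costs.
The natural extension to terms with more than two variables is a sum of
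$L^\natural$-convex functions~\cite{Murota03,KS09}. On the domain $\{0,1\}^n$
this is decomposable submodular minimization~\cite{Kolmogorov12,ENV17}.

Much faster algorithms are known when the function values are short numbers.
Minimum cost flow with polynomially bounded integer data can be solved in
almost-linear~\cite{CKLPPS22}, and now nearly-linear~\cite{Wice26}, time.
The first of these algorithms also handles convex costs of bounded magnitude
that come with self-concordant barriers, up to a small additive error in the
objective. Axiotis \textit{et al.}~\cite{AKMSV21} reduced integer-valued
decomposable submodular minimization to maximum flow.

All of these methods measure progress by the objective value, so they pay for
the number of bits in it. This number is not controlled by $m$ and $U$. The cost
$|z_v-z_u|^p$ spans $p\log U$ bits, and a point with very small objective error
can be far from the minimizer wherever the costs are comparatively flat. Even for
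minimum $s$-$t$ cut with real capacities, which is a case of~\eqref{eq:tension}
with $U=1$, we know of no general bound that is polynomially smaller than
$O(mn)$~\cite{Orlin13,DOSV26}.

Our result removes the dependence on function values. We show that a sum of
$L^\natural$-convex terms with at most $r$ variables each can be minimized
exactly, with high probability, using
\[
m^{1+o(1)}\poly(r)\log U
\]
evaluations and arithmetic operations (Theorem~\ref{thm:main}).
Problem~\eqref{eq:tension} is the case $r=2$. The exponent of $m$ is optimal, and
some dependence on $U$ is unavoidable for nonlinear costs~\cite{Hochbaum94}.

The algorithm measures progress by what it has learned about a fixed minimizer.
Each edge carries a probability density for the difference across it, and the
potential function is the negative log-likelihood of the minimizer. The standard
deviations of the densities serve as edge lengths. An iteration has three steps:
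\begin{enumerate}
\item If the means sum to a large value around some cycle, relative to its
length, shift the density of a random edge on the cycle.
\item Otherwise, treat a subgradient of the objective as a demand, and route it
with approximately minimum total length. Shift the density of a random edge in
this routing, or trim a density on an edge where the objective bends.
\item If the modified density has become very concentrated, fix the difference
across its edge.
\end{enumerate}

The second step is normalized by the cost of the routing and the amount of bending,
so the scale of the objective cancels. Each iteration lowers the potential by
$m^{-o(1)}/\poly(r)$ in expectation, and when $U \le m$ the potential starts at
$O(m\log m)$. The quality of the routing affects only the number of iterations.
We can therefore afford a loss of $m^{o(1)}$, and maintain the routing through a
sequence of size reductions.

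Several ingredients come from earlier work. The reweighting is the exponential
weights method~\cite{AHK12}. Progress along approximate min-ratio cycles was
introduced in~\cite{CKLPPS22}, and we use the data structures
of~\cite{CKLMP24,KMP24} as black boxes. Sampling edges from a path in place of
updating all of them appears in~\cite{BGS21}. Fixing a direction once the search
region is thin in it is a familiar step in cutting plane methods for integral
minimizers~\cite{Jiang21}.

Section~\ref{sec:background} states the tools that we cite and derives the
routines that we need from them. Section~\ref{sec:algo} contains the algorithm
and its analysis. The result has three limitations:
\begin{enumerate}
\item The algorithm is Monte Carlo, and it does not produce a dual solution. For
instance, it finds a minimum cut without finding a maximum flow.
\item Our bounds count operations on function values at unit cost, as
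in~\cite{AHO03}. They are not bounds on bit complexity.
\item The variables are vertex potentials. We do not obtain the corresponding
bound for integer flows with arbitrary convex costs, where the geometry would be
that of cuts instead of distances.
\end{enumerate}

\section{Background}
\label{sec:background}

Running times count oracle calls, arithmetic operations and comparisons on real
numbers, and draws of uniform random numbers. The notation $\Ot(\cdot)$ hides
powers of $\log m$, and high probability means probability $1-m^{-c}$ for any
desired constant $c$. We assume $U\ge 2$, and write $x^+=\max\{x,0\}$.

An edge $\{u,v\}$ gives two \emph{arcs}, $(u,v)$ and $(v,u)$. For an arc
$a=(u,v)$ and a vector $\pi$ on the vertices, let $x_a(\pi)=\pi_v-\pi_u$.
Intervals, densities and estimates for this difference are stored for one
orientation of each edge, and are reflected about zero for the other.
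For a flow $f$, the vector $\partial f$ lists the net inflows at the vertices.
Given edge lengths $\sigma$, we let $\cost(f)=\sum_e\sigma_e|f_e|$, and
$\opt_G(b)$ is the least cost of a flow in $G$ with $\partial f=b$. By linear
programming duality,
\begin{equation}\label{eq:dual}
\opt_G(b)=\max\{\ip{b}{\phi} : |x_e(\phi)|\le\sigma_e \text{ for all } e\}.
\end{equation}

\subsection{Discrete Convex Functions}

A function $F:\Z^S\to\R$ is submodular if
$F(\pi\wedge\pi')+F(\pi\vee\pi')\le F(\pi)+F(\pi')$, where $\wedge$ and $\vee$
are the coordinatewise minimum and maximum. A function $f:\Z^S\to\R$ is
\emph{$L^\natural$-convex} if $(\pi_0,\pi)\mapsto f(\pi-\pi_0\one)$ is
submodular. Examples are convex functions of one variable, convex functions of a
difference, and Lov\'asz extensions of submodular set functions~\cite{Murota03}.
Our terms are finite everywhere, and hard constraints are listed separately. A
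convex function given only on an interval is extended linearly beyond it.

\begin{definition}
An \emph{instance} consists of submodular \emph{terms} $F_j:\Z^{S_j}\to\R$ with
$S_j\subseteq V$, $2\le|S_j|\le r$ and $F_j(\pi+\one)=F_j(\pi)$. Its graph $G$ is
the multigraph on $V$ with a separate clique on each $S_j$. We require $G$ to be
connected, and from now on $m$ is its number of edges. Each edge $e$ has a closed
interval $I_e$ with integer endpoints, and $\pi\in\R^V$ is \emph{feasible} if
$x_e(\pi)\in I_e$ for all $e$. The goal is to minimize $F=\sum_jF_j$ over
feasible integer points. The instance is \emph{bounded} if
$0\in I_e\subseteq[-m,m]$ for all $e$.
\end{definition}

To put a sum of $L^\natural$-convex functions in this form, add a root $0$ and
substitute $z_v=\pi_v-\pi_0$. Each constraint, including $|z_v|\le U$, becomes an
edge whose term is zero, and all intervals are intersected with $[-2U,2U]$.
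This increases $r$ by one and $m$ by a factor of $O(r^2)$. By duplicating
constraints, we may also assume that $m$ is a sufficiently large power of two.

We extend each term to real points by
\begin{equation}\label{eq:ext}
F_j(\pi)=\int_0^1F_j(\lfloor\pi+\theta\one\rfloor)\,d\theta .
\end{equation}
The extension is still submodular and invariant under adding constants. The
points $\lfloor\pi+\theta\one\rfloor$ have mean $\pi$, and they satisfy every
integer bound on differences that $\pi$ satisfies. Hence an integer minimizer is
also a minimizer over feasible real points. For $s>0$, we call $\pi$
\emph{$s$-optimal} if it minimizes $F$ over the feasible points of $s\Z^V$.

\begin{theorem}[Chapters 7 and 10 of~\cite{Murota03}]
\label{thm:dca}
The following hold for every instance and every positive integer $s$.
\begin{enumerate}
\item \label{dca:ext} The extension~\eqref{eq:ext} is convex. A subgradient at a
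given point is obtained from $|S_j|+1$ values of $F_j$, after sorting the
fractional parts of the point.
\item \label{dca:local} If a feasible $\pi\in s\Z^V$ is not $s$-optimal, then for
some $X\subseteq V$ the point $\pi+s\one_X$ is feasible and has smaller value.
\item \label{dca:prox} If $\pi$ is $2s$-optimal, then there is an $s$-optimal
$\pi'$ with $\pi\le\pi'\le\pi+(|V|-1)s\one$.
\item \label{dca:small} An $L^\natural$-convex function of $r$ variables can be
minimized subject to integer bounds of magnitude $O(m)$ on all variables and
their differences in $\poly(r)\log m$ time, given a feasible point.
\end{enumerate}
\end{theorem}

We handle terms with more than two variables by comparing them to functions of
single differences. The next lemma adapts the approximation of submodular set
functions by directed cuts~\cite{DDSSS13}, which is also used in~\cite{AKMSV21}.

\begin{lemma}
\label{lem:pairs}
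Let $D_j=\{\pi\in\R^{S_j}:\max\pi-\min\pi\le2m\}$, let $p\in D_j$, and let $y$ be
a subgradient of $F_j$ at $p$. For the arcs $a$ of the clique on $S_j$ and for
$|x|\le2m$, define
\[
R_j(\pi)=F_j(\pi)-F_j(p)-\ip{y}{\pi-p},\qquad
g_a(x)=\min\{R_j(\pi):\pi\in D_j,\ x_a(\pi)=x\}.
\]
Then $g_a$ is convex, nonnegative, zero at $x_a(p)$, and linear between
consecutive integers. It can be evaluated in $\poly(r)\log m$ time, and every
$\pi\in D_j$ satisfies
\[
\max_a g_a(x_a(\pi))\ \le\ R_j(\pi)\ \le\ \sum_a g_a(x_a(\pi)).
\]
\end{lemma}

\begin{proof}
The entries of $y$ sum to zero. So $R_j$ is convex, nonnegative, submodular and
invariant under adding constants. This gives the first three properties and the
left inequality.

Suppose that $\pi$ attains $g_a(x)$. Then $R_j(\pi)$ is the average of $R_j$ over
the points $\lfloor\pi+\theta\one\rfloor\in D_j$. Their differences across $a$ lie
in $\{\lfloor x\rfloor,\lceil x\rceil\}$ and have mean $x$. Together with
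convexity, this shows that $g_a$ is linear between integers. It also shows that
for integer $x$ the minimum is attained at an integer point, so it can be found by
Theorem~\ref{thm:dca}(\ref{dca:small}).

For the right inequality, let $\pi^{uv}$ attain $g_{(u,v)}(\pi_v-\pi_u)$, shifted
so that it agrees with $\pi$ at $u$ and $v$. The point
$\bigwedge_{v\ne u}\pi^{uv}$ is at most $\pi$ and agrees with it at $u$, so
$\pi=\bigvee_u\bigwedge_{v\ne u}\pi^{uv}$. A nonnegative submodular function is
subadditive under both $\wedge$ and $\vee$, which completes the proof.
\end{proof}

\subsection{Log-Concave Densities}

\begin{lemma}
\label{lem:lc}
Let $X$ have a log-concave density $q$ on a closed interval, with mean $\mu$ and
standard deviation $s$.
\begin{enumerate}
\item \label{lc:tail} $q(x)\le(4/s)\exp(-|x-\mu|/(32s))$ for all $x$.
\item \label{lc:spread} $\E(X-\mu)^+=\E(\mu-X)^+\ge s/8$. In particular, the
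interval contains $\mu\pm s/8$.
\item \label{lc:update} Let $h$ be convex and $(4\eta/s)$-Lipschitz, where $\eta$
is below a small absolute constant. Then the density $q'\propto qe^{-h}$ is
log-concave, its mean is within $s$ of $\mu$, its standard deviation is in
$[s/2,2s]$, and
\[
\ln\frac{q(x)}{q'(x)}\le h(x)-\E h(X)+O(\eta^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $\mu=0$ and $s=1$. By Lemma 5.5 of~\cite{LV07}, $q\le1$ and
$q(0)\ge1/8$. If $q(32)>1/32$, then $q>1/32$ on all of $[0,32]$, which is
impossible. So $q(32)\le q(0)/4$, and log-concavity gives $q(x)\le4^{-x/32}$ for
$x\ge32$. The same holds on the negative side, which proves the first part.
For the second, $\E|X|\ge\int_0^{1/2}(1-2t)\,dt=1/4$.

For the third, let $Z=h(X)-\E h(X)$, so that $|Z|\le4\eta(1+|X|)$. The first part
gives $\E[(1+|X|)^3e^{|Z|}]=O(1)$. Therefore
\[
1\le\E e^{-Z}\le1+\E[Z^2e^{|Z|}]=1+O(\eta^2),
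\]
and the first two moments of $q'$ differ from those of $q$ by $O(\eta)$. Finally,
$\ln(q(x)/q'(x))=h(x)-\E h(X)+\ln\E e^{-Z}$.
\end{proof}

\subsection{Dynamic Cycles and Paths}

The two data structures that we cite are deterministic, so they can be used with
adaptive updates. We apply them to graphs with $O(m)$ edges and lengths in
$[m^{-5},m]$, for polynomially many updates, and give them only numbers with
$O(\log m)$ bits. A change to an edge is a deletion followed by an insertion.
We fix one parameter $\alpha=m^{o(1)}$, with $\alpha\ge\log m$, that bounds all of
their overheads.

Suppose each arc has a length $\sigma_a$ and a value $c_a$, where $c_a$ changes
sign when $a$ is reversed. For a multiset $W$ of arcs, $\sigma(W)$ and $c(W)$
denote the sums over $W$, with multiplicity.

\begin{theorem}[Section 3 of~\cite{CKLMP24}, paraphrased; see also~\cite{KMPS26}]
\label{thm:cycle}
There is a data structure with initialization time $\alpha m$ and amortized time
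$\alpha$ per edge insertion or deletion that maintains a forest whose edges are
copies of edges of the graph. Let $\gamma$ be the maximum of $c(C)/\sigma(C)$ over
cycles $C$. Whenever $\gamma>0$, the data structure provides a multiset $W$ of
arcs that forms a circulation and satisfies $c(W)/\sigma(W)\ge\gamma/\alpha$.
It is given as at most $\alpha$ paths in the forest and $\alpha$ further arcs.
\end{theorem}

By keeping the forest in a dynamic tree~\cite{ST83}, we can compute $c(W)$ and
$\sigma(W)$, and draw an element of $W$ with probability proportional to its
length, in $\Ot(\alpha)$ time. The same data structure lets us sample from short
paths.

\begin{corollary}
\label{cor:path}
In a connected graph with changing lengths, the following operation
$\textsc{Path}(u,v,d)$ can be supported in $\Ot(\alpha)$ amortized time. Given
$u\ne v$ and $d\ge\dist(u,v)$, it returns a random arc $a$ or nothing, so that for
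every $\phi\in\R^V$,
\[
\E\left[\frac{x_a(\phi)}{\sigma_a}\right]=\frac{\phi_v-\phi_u}{2\alpha d}.
\]
Returning nothing contributes zero to the expectation.
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:cycle} with all values zero, and temporarily insert an arc
$(v,u)$ with value $1$ and length $m^{-5}$. Then $\gamma\ge1/(2d)$. So $k=c(W)$ is
positive and $\sigma(W)\le2\alpha kd$. The elements of $W$ that are not copies of
the new edge form a flow of value $k$ from $u$ to $v$. Return each of them with
probability $\sigma_a/(2\alpha kd)$.
\end{proof}

\subsection{Vertex Sparsifiers and Dynamic Routing}

\begin{theorem}[Theorem 1.1 of~\cite{KMP24}, in the detailed form proved there]
\label{thm:sparsifier}
There is a data structure with initialization time $\alpha m$ that processes edge
insertions and deletions in $G$, and insertions and deletions in a terminal set
$A$, in amortized time $\alpha$. It explicitly maintains a graph $H$ with
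$A\subseteq V(H)\subseteq V(G)$ and at most $\alpha(|A|+1)$ vertices and edges,
such that
\begin{enumerate}
\item $\dist_H(u,v)\ge\dist_G(u,v)$ for all $u,v\in V(H)$, and
\item $\dist_H(u,v)\le\alpha\dist_G(u,v)$ for all $u,v\in A$.
\end{enumerate}
\end{theorem}

We discard the loops of $H$ and cap its lengths at $m^2$, which bounds all finite
distances in $G$. Its lengths then lie in $[m^{-5},m^2]$.

To use these sparsifiers, we need to move a demand cheaply onto a small set of
vertices. The argument follows the use of random hierarchical partitions for
sparse recovery under the earth mover distance~\cite{IP11}.

\begin{lemma}
\label{lem:reduce}
Let $H$ be a graph of size $|H|\le m^{O(1)}$ with lengths in $[m^{-5},m^2]$, let
$b$ sum to zero on each of its components, and let $k\ge0$ be an integer. In
$\Ot(|H|)$ time we can find a flow $f$ such that $b-\partial f$ has $O(k\log m)$
nonzero entries. With high probability,
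$\cost(f)\le O(\log^2m)\cost(f')$ for every flow $f'$ on $H$ such that
$b-\partial f'$ has at most $k$ nonzero entries.
\end{lemma}

\begin{proof}
Randomized ball growing~\cite{Bartal96} partitions a graph, in nearly-linear time,
into clusters that each have a center and a spanning tree of radius at most $\rho$
around it. An edge of length $\ell$ is cut with probability $O(\ell\log m/\rho)$.
Start with the components of $H$ at level $0$, with shortest path trees of radius
at most $\rho_0=m^{O(1)}$. Form level $i$ by partitioning each cluster of level
$i-1$ with radius $\rho_i=\rho_0/2^i$. After $K=O(\log m)$ levels all clusters are
single vertices.

Write $z(C)$ for the center of a cluster $C$, $C^\uparrow$ for its parent, and
$b(C)$ for its total demand. By telescoping,
\[
b=\sum_{i=1}^{K}\ \sum_{C\text{ at level }i}
b(C)\left(\one_{z(C)}-\one_{z(C^\uparrow)}\right).
\]
Give a summand at level $i$ the weight $|b(C)|\rho_{i-1}$. Omit the $kK$ heaviest
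summands, and route each of the others on the tree of $C^\uparrow$. This takes
linear time per level. It leaves at most $2kK$ nonzero entries, and the cost is at
most the weight that remains.

Now fix a cheapest admissible $f'$. At most $kK$ clusters at positive levels meet
the support of $b-\partial f'$. So the remaining weight is at most the total weight
of all other clusters. For each of these, $|b(C)|$ is at most the sum of $|f'_e|$
over the edges leaving $C$. An edge of length $\ell$ joins different clusters of
level $i$ with probability $O(\ell\log m/\rho_i)$. The expected remaining weight is
thus $O(K\log m)\cost(f')$. By Markov's inequality, the cheapest of $O(\log m)$
independent trials has the stated guarantee.
\end{proof}

Alternating between this reduction and vertex sparsification gives our routing
structure. A \emph{shipment} is a tuple $(u,v,w,d)$ with $u\ne v$, $w>0$ and
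$d\ge\dist_G(u,v)$.

\begin{lemma}
\label{lem:router}
Let $G$ be connected, and let $b\in\R^V$ sum to zero. Suppose that edge lengths and
entries of $b$ are changed adaptively, in batches that preserve the zero sum, with
$Q\le m^{O(1)}$ changes in total. In $(m+Q)m^{o(1)}$ time we can explicitly
maintain a list of shipments with $\sum w(\one_v-\one_u)=b$. There is a
$\beta=m^{o(1)}$ such that
\[
\sum wd\le\beta\opt_G(b)
\]
holds as long as no call to Lemma~\ref{lem:reduce} has failed.
\end{lemma}

\begin{proof}
Let $L=\lceil\sqrt{\log m/\log\alpha}\,\rceil$, so that $m^{1/L}$ and
$\alpha^{O(L)}$ are both $m^{o(1)}$. For $0\le i\le L$ let
$k_i=\lfloor m^{1-(i+1)/L}\rfloor$. In particular, $k_{L-1}=1$ and $k_L=0$.
Level $i$ has a graph $H_i$, a demand $b_i$, and a flow $f_i$ on $H_i$. We set
\[
H_0=G,\qquad b_0=b,\qquad b_{i+1}=b_i-\partial f_i .
\]
For $i\ge1$, the graph $H_i$ is maintained by its own copy of
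Theorem~\ref{thm:sparsifier}, run on $G$ with the support of $b_i$ as terminals.

A \emph{change} at level $i$ is an edge insertion or deletion in $H_i$, or a change
to one entry of $b_i$. After each batch we process the levels in increasing order.
A deleted edge loses its flow, and an inserted edge starts with none. At the start,
and whenever more than $k_i$ changes have occurred since the last rebuild, we
rebuild $f_i$ by applying Lemma~\ref{lem:reduce} to $H_i$ and $b_i$ with $k=2k_i$.
Since $k_L=0$, we have $b_{L+1}=0$ after every batch. The edges that carry flow in
$f_0,\dots,f_L$, with their lengths, are then shipments that sum to $b$.

To bound the cost, let $H_i^\circ$ and $b_i^\circ$ be the graph and demand at the
last rebuild. Take an optimal flow for the current $b_i$ in the current $H_i$, and
remove the edges inserted since then. The result is a flow $f'$ on $H_i^\circ$ for
which $b_i^\circ-\partial f'$ has at most $2k_i$ nonzero entries. The cost of $f_i$
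has not increased since the rebuild, so
\[
\cost(f_i)\le O(\log^2m)\opt_{H_i}(b_i)\le O(\alpha\log^2m)\opt_G(b_i).
\]
Adaptivity does not matter here, because Lemma~\ref{lem:reduce} covers all $f'$ at
once. We also have $\opt_G(b_{i+1})\le\opt_G(b_i)+\cost(f_i)$. By induction,
$\sum_i\cost(f_i)\le\alpha^{O(L)}\opt_G(b)$.

For the running time, $b_{i+1}$ has $O(k_i\log m)$ nonzero entries after every
batch. So a rebuild at level $i$ changes $O(k_i\log m)$ entries of $b_{i+1}$, and
takes time $\Ot(|H_i|)=\Ot(\alpha m^{1/L}(k_i+1))$. We charge both to the $k_i+1$ or
more changes that caused it. If $Q_i$ counts the changes at level $i$, then
$Q_0=O(Q)$ and $Q_{i+1}\le\Ot(\alpha)(Q_i+Q+m)$. The total time is
$(m+Q)m^{1/L}\alpha^{O(L)}$.
\end{proof}

\section{Reweighting Algorithm}
\label{sec:algo}

We first solve bounded instances, and then handle general $U$ by scaling. The
parameters are
\[
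\epsilon=\frac{1}{60r^2},\qquad
\kappa=\frac{\epsilon}{60\alpha\beta},\qquad
\eta=\frac{\kappa}{C\alpha},\qquad
T=\left\lceil\frac{100\,m\ln(16m^5)}{\eta^2}\right\rceil ,
\]
where $C$ is a sufficiently large absolute constant. The state of the algorithm
has three parts.

\paragraph{Edges.}
Every edge is either \emph{active} or \emph{frozen}, and has a length $\sigma_e$
and an estimate $\xh_e$. An active edge also has a log-concave density $q_e$ on
$I_e$, with mean $\mu_e$ and standard deviation $s_e$. Its length and estimate are
$O(\log m)$-bit numbers that satisfy
\begin{equation}\label{eq:estimates}
\sigma_e\le s_e\le4\sigma_e,\qquad|\xh_e-\mu_e|\le\eta\sigma_e .
\end{equation}
As soon as $\sigma_e<m^{-4}$, the edge is frozen permanently: we round $\xh_e$ to
the nearest integer and set $\sigma_e=m^{-5}$. The connected components formed by
the frozen edges are called \emph{blocks}, and $\rep(v)$ is a representative of the
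block of $v$.

\paragraph{Terms.}
For each term we keep a point $p^j\in\R^{S_j}$ such that, on the edges of its clique,
\begin{equation}\label{eq:local}
|x_e(p^j)-\xh_e|\le3\kappa\sigma_e\ \text{ if $e$ is active},\qquad
x_e(p^j)=\xh_e\ \text{ if $e$ is frozen}.
\end{equation}
If these difference constraints have no solution, we set $p^j=0$. For an arc $a$ of
this clique, let $t_a=x_a(p^j)$. By Lemma~\ref{lem:lc}(\ref{lc:spread}), we always
have $t_a\in I_a$. We compute a subgradient $y^j$ of $F_j$ at $p^j$, and define
$R_j$ and $g_a$ as in Lemma~\ref{lem:pairs}. The \emph{bending} of an active arc is
\[
\lambda_a=\frac{g_a(t_a+\epsilon\sigma_a)}{\epsilon\sigma_a}\ \ge\ 0 .
\]

\paragraph{Demand.}
Let $y=\sum_jy^j$, and move it to the representatives to get
$b=\sum_vy_v\one_{\rep(v)}$. Then $b$ sums to zero, and $\ip{b}{\phi}=\ip{y}{\phi}$
whenever $\phi$ is constant on blocks. We maintain shipments for $b$ by
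Lemma~\ref{lem:router}. We also run Theorem~\ref{thm:cycle} with lengths $\sigma$
and values $\xh$.

\medskip

Densities are changed by two operations on an arc $a$:
\[
\textsc{Shift}(a):\ \ q_a(x)\leftarrow q_a(x)\,e^{-\eta x/\sigma_a},\qquad
\textsc{Trim}(a):\ \ q_a(x)\leftarrow q_a(x)\,e^{-\eta(x-t_a)^+/\sigma_a}.
\]
Each is followed by renormalizing the density and bringing the rest of the state up
to date. On a frozen arc they do nothing. Figure~\ref{fig:algo} shows the complete
routine.

\begin{figure}[ht]
\noindent\fbox{\begin{minipage}{0.97\textwidth}
$\pi=\textsc{BoundedMinimize}(G,\{F_j\},\{I_e\})$
\begin{enumerate}
\item Freeze each edge whose interval is a single point, at that point. Give every
other edge the uniform density on $I_e$.
\item Repeat at most $T$ times:
\begin{enumerate}
\item \label{ln:cycle} If Theorem~\ref{thm:cycle} provides $W$ with
$\xh(W)/\sigma(W)\ge\kappa/\alpha$, draw $a$ from $W$ with probability proportional
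to length and call $\textsc{Shift}(a)$.
\item \label{ln:objective} Otherwise, give weight $2\alpha wd$ to each shipment
$(u,v,w,d)$ and weight $\lambda_a\sigma_a/r^2$ to each active arc $a$. If the total
weight $N$ is positive, draw one item with probability proportional to weight.
\begin{itemize}
\item For a shipment, call \textsc{Shift} on the arc returned by
$\textsc{Path}(u,v,d)$, if there is one.
\item For an arc $a$, call $\textsc{Trim}(a)$.
\end{itemize}
\item \label{ln:finish} If instead $N=0$, return a feasible integer $\pi$ that has
$x_e(\pi)=\xh_e$ on frozen edges and $g_a(x_a(\pi))=0$ on all arcs. If none is
found, return $0$.
\end{enumerate}
\item Return $0$.
\end{enumerate}
\end{minipage}}
\caption{Minimization of a Bounded Instance}
\label{fig:algo}
\end{figure}

For the analysis, fix an integer minimizer $\pi^*$ before the algorithm starts, and
write $x_a^*=x_a(\pi^*)$. The potential is
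\[
\Psi=\sum_e\ln\frac{8m^4}{q_e(x_e^*)} ,
\]
where the sum is over the initially active edges, and a frozen edge keeps its last
density. Initially $\Psi\le m\ln(16m^5)$. We call a state \emph{good} if
$\Psi\le m^2$ and no call to Lemma~\ref{lem:reduce} has failed so far.

\begin{lemma}
\label{lem:frozen}
We always have $\Psi\ge0$. In a good state, $\xh_e=x_e^*$ on every frozen edge.
\end{lemma}

\begin{proof}
A density is modified only when $s_e\ge\sigma_e\ge m^{-4}$. So
Lemma~\ref{lem:lc}(\ref{lc:update}) gives $s_e\ge m^{-4}/2$ at all times. By
Lemma~\ref{lem:lc}(\ref{lc:tail}), the summand of $\Psi$ for $e$ is at least
$|x_e^*-\mu_e|/(32s_e)\ge0$. An edge frozen during the loop has $s_e<4m^{-4}$. In a
good state it therefore has $|x_e^*-\mu_e|\le128m^{-2}$, and its estimate was
rounded to $x_e^*$.
\end{proof}

The next lemma is the only place where optimality of $\pi^*$ drives progress.
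Let $M=\opt_G(b)$ and $\Lambda=\sum_a\lambda_a\sigma_a$, where sums involving
$\lambda_a$ range over the active arcs. Let $X_a$ be a random variable with density
$q_a$.

\begin{lemma}
\label{lem:margin}
Suppose that the state is good and the test in Line~\ref{ln:cycle} fails. Then there
is a feasible $\pt\in\R^V$ such that $\pi^*-\pt$ is constant on blocks,
$|x_a(\pt)-\mu_a|\le4\kappa\sigma_a$ on active arcs,
$\sum_jR_j(\pt)\le2\epsilon\Lambda$, and
\begin{equation}\label{eq:margin}
\ip{b}{\pi^*-\pt}+\frac1{r^2}\sum_a\lambda_a
\Big((x_a^*-t_a)^+-\E(X_a-t_a)^+\Big)\ \le\ -\frac{\epsilon M}{6}-3\epsilon\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Since the test fails, the sum of $\xh$ around any cycle is at most $\kappa$ times
its length. So the difference constraints $|x_e(\pi)-\xh_e|\le\kappa\sigma_e$, over
all edges, have a solution $\pi$. Set
\[
\pt_v=\pi_{\rep(v)}+\pi_v^*-\pi_{\rep(v)}^* .
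\]
The vertex $v$ is joined to $\rep(v)$ by a frozen path of length at most $m^{-4}$,
on which $\xh=x^*$. Hence $|\pt_v-\pi_v|\le\kappa m^{-4}$. It follows that
$|x_e(\pt)-\xh_e|\le3\kappa\sigma_e$ on active edges, and $x_e(\pt)=\xh_e$ on frozen
edges. In particular, every system~\eqref{eq:local} is solvable, so every $p^j$
satisfies it. On an active arc, both $x_a(\pt)$ and $t_a$ are then within
$4\kappa\sigma_a$ of $\mu_a$. On a frozen arc both equal $x_a^*$.

Next we construct a point to compare with $\pi^*$. Take a maximizer
in~\eqref{eq:dual}, and replace its value at each $v$ by its value at $\rep(v)$. The
resulting $\phi$ is constant on blocks, has $\ip{b}{\phi}=M$, and has
$|x_e(\phi)|\le\sigma_e+2m^{-4}\le3\sigma_e$ on active edges. Let
\[
\pi'=\pt-\frac{\epsilon}{6}\phi .
\]
On active arcs,
\[
|x_a(\pi')-\mu_a|\le\Big(4\kappa+\frac\epsilon2\Big)\sigma_a\le\frac{\sigma_a}{8},
\qquad
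|x_a(\pi')-t_a|\le\Big(8\kappa+\frac\epsilon2\Big)\sigma_a\le\epsilon\sigma_a .
\]
On frozen arcs, $x_a(\pi')=t_a=x_a^*$. So $\pi'$ is feasible by
Lemma~\ref{lem:lc}(\ref{lc:spread}).

If $a$ is active and $\bar a$ is its reverse, convexity gives
$g_a(x_a(\pi'))\le\epsilon\sigma_a(\lambda_a+\lambda_{\bar a})$. If $a$ is frozen,
this value is zero. The upper bound in Lemma~\ref{lem:pairs} then gives
\begin{equation}\label{eq:upper}
\sum_jR_j(\pi')\le2\epsilon\Lambda .
\end{equation}
The same estimates with $\phi$ replaced by $0$ show that $\pt$ is feasible and that
$\sum_jR_j(\pt)\le2\epsilon\Lambda$.

In the other direction, every active arc satisfies
$g_a(x)\ge\lambda_a((x-t_a)^+-\epsilon\sigma_a)$. This holds by convexity when
$x\ge t_a+\epsilon\sigma_a$, and by nonnegativity otherwise. A clique has at most
$r^2$ arcs, so the lower bound in Lemma~\ref{lem:pairs} gives
\begin{equation}\label{eq:lower}
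\sum_jR_j(\pi^*)\ge\frac1{r^2}\sum_a\lambda_a(x_a^*-t_a)^+-\epsilon\Lambda .
\end{equation}

Up to an additive constant, $F(\cdot)$ equals $\ip{y}{\cdot}+\sum_jR_j(\cdot)$.
Also, $\ip{y}{\pi^*-\pi'}=\ip{b}{\pi^*-\pt}+\epsilon M/6$. Substituting
\eqref{eq:upper} and~\eqref{eq:lower} into $F(\pi^*)\le F(\pi')$ yields
\[
\ip{b}{\pi^*-\pt}+\frac1{r^2}\sum_a\lambda_a(x_a^*-t_a)^+
\le-\frac{\epsilon M}{6}+3\epsilon\Lambda .
\]
Finally, Lemma~\ref{lem:lc}(\ref{lc:spread}) gives
$\E(X_a-t_a)^+\ge\sigma_a/8-4\kappa\sigma_a\ge\sigma_a/10$. So
$r^{-2}\sum_a\lambda_a\E(X_a-t_a)^+\ge6\epsilon\Lambda$, and subtracting this
proves~\eqref{eq:margin}.
\end{proof}

\begin{lemma}
\label{lem:progress}
An iteration that starts in a good state and does not reach Line~\ref{ln:finish}
decreases $\Psi$ by at least $\eta^2$ in expectation.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lc}(\ref{lc:update}), multiplying $q_a$ by $e^{-h}$ changes $\Psi$
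by at most $h(x_a^*)-\E h(X_a)+O(\eta^2)$. It suffices to show that the expectation
of the main term $h(x_a^*)-\E h(X_a)$ is at most $-\eta\kappa/\alpha=-C\eta^2$.

In Line~\ref{ln:cycle}, the values $x_a^*$ sum to zero over the circulation $W$, and
they equal $\xh_a$ on frozen arcs. By~\eqref{eq:estimates}, the expectation is
\[
\frac{\eta}{\sigma(W)}\sum_{a\in W\text{ active}}(x_a^*-\mu_a)
\ \le\ -\eta\,\frac{\xh(W)}{\sigma(W)}+\eta^2
\ \le\ -\frac{\eta\kappa}{\alpha}+\eta^2 ,
\]
and the last $\eta^2$ can be absorbed in the $O(\eta^2)$ term.

In Line~\ref{ln:objective}, take $\pt$ from Lemma~\ref{lem:margin} and let
$\Delta=\pi^*-\pt$. The main term of $\textsc{Shift}(a)$ is at most
$\eta\,x_a(\Delta)/\sigma_a+4\eta\kappa$. This also holds for frozen arcs, where
nothing changes and $x_a(\Delta)=0$. By Corollary~\ref{cor:path}, the shipments
together contribute at most
\[
\sum_{(u,v,w,d)}\frac{2\alpha wd}{N}\cdot\eta\,\frac{\Delta_v-\Delta_u}{2\alpha d}
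+4\eta\kappa=\frac{\eta}{N}\ip{b}{\Delta}+4\eta\kappa .
\]
The calls to \textsc{Trim} contribute $\eta/N$ times the second summand on the left
of~\eqref{eq:margin}. Lemma~\ref{lem:router} gives $N\le2\alpha\beta M+\Lambda$, so
the total is at most
\[
-\frac{\eta}{N}\left(\frac{\epsilon M}{6}+3\epsilon\Lambda\right)+4\eta\kappa
\ \le\ -\frac{\eta\epsilon}{12\alpha\beta}+4\eta\kappa\ =\ -\eta\kappa . \qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:finish}
If Line~\ref{ln:finish} is reached in a good state, then its constraints have a
solution, and every solution is a minimizer.
\end{lemma}

\begin{proof}
Since $N=0$, we have $b=0$ and $\Lambda=0$. If $\pi$ agrees with $\xh$ on the frozen
edges, then $\pi-\pi^*$ is constant on blocks, so $\ip{y}{\pi}=\ip{y}{\pi^*}$. On
such points, $F$ differs from $\sum_jR_j\ge0$ by a constant. The feasible point
$\pt$ of Lemma~\ref{lem:margin} has $\sum_jR_j(\pt)=0$, and hence
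$\sum_jR_j(\pi^*)=0$. By Lemma~\ref{lem:pairs}, a feasible point has $\sum_jR_j=0$
exactly when all the $g_a$ vanish on it. So $\pi^*$ is a solution, and every
solution has the same value as $\pi^*$.
\end{proof}

\begin{lemma}
\label{lem:bounded}
\textsc{BoundedMinimize} runs in $m^{1+o(1)}\poly(r)$ time and always returns a
feasible integer point. This point is a minimizer with probability at least $0.95$.
\end{lemma}

\begin{proof}
Let $\Psi_i$ be the potential after $i$ iterations. Stop the process at the first
state that is not good or that leads to Line~\ref{ln:finish}. By
Lemmas~\ref{lem:frozen} and~\ref{lem:progress}, the stopped sequence
$\Psi_i+\eta^2i$ is a nonnegative supermartingale. It lasts for $T$ iterations with
probability at most $\Psi_0/(\eta^2T)\le0.01$. It exceeds $m^2$ with probability at
most $\Psi_0/m^2=o(1)$. The polynomially many calls to Lemma~\ref{lem:reduce} all
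succeed with high probability. Outside these failure events,
Lemma~\ref{lem:finish} applies.

There are at most $T=m^{1+o(1)}\poly(r)$ iterations, and each modifies at most one
density. The logarithm of an unnormalized density is piecewise linear, with at most
$T$ breakpoints. A balanced search tree lets us update and evaluate it in
$O(\log m)$ time. To restore~\eqref{eq:estimates}, we take Riemann sums with spacing
$\eta^2\sigma_e$ over the part of $I_e$ within $\sigma_e/\eta$ of $\xh_e$, using the
old values of $\sigma_e$ and $\xh_e$. In the coordinate $(x-\xh_e)/\sigma_e$, the
new density is unimodal and has exponential tails with absolute constants, by
Lemma~\ref{lem:lc}. So the integrands for its moments of order at most two have total
variation $O(1)$, and the sums have error $O(\eta^2)$. Exponentials are computed
relative to the largest sampled value, to accuracy $\eta^{10}$. All of this takes
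$\Ot(\eta^{-3})$ time.

The modified edge belongs to one term. We recompute $p^j$ by the Bellman--Ford
algorithm, and then $y^j$ and the bendings, in $\poly(r)\log m$ time. Blocks are
kept in a union-find structure, and merging two of them changes two entries of $b$.
An iteration therefore changes one edge and $O(r)$ entries of $b$. The data
structures of Section~\ref{sec:background} process these in $m^{o(1)}r$ amortized
time. The weights in Line~\ref{ln:objective} are kept in a tree of partial sums.

In Line~\ref{ln:finish}, the zero set of $g_a$ is an interval with integer
endpoints, which we find by binary search. What remains is a system of $O(m)$
difference constraints with integer bounds of magnitude $O(m)$. One shortest path
computation with negative lengths solves it in $\Ot(m)$ time with high
probability~\cite{BNW22}. We stop that computation if it runs longer.
\end{proof}

\begin{theorem}
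\label{thm:main}
Consider a sum of real-valued $L^\natural$-convex functions with at most $r$
variables each, given by evaluation oracles. Let the variables be integers in
$[-U,U]$, subject to integer bounds on variables and on differences, and let $m$
bound the number of variables, terms and constraints. In
$m^{1+o(1)}\poly(r)\log U$ time we can, with high probability, find an exact
minimizer or correctly report that the constraints are infeasible.
\end{theorem}

\begin{proof}
Convert the problem to an instance, and suppose first that a feasible integer point
is known. After translating it to $0$, all intervals lie in $[-4U,4U]$. Let $s_0$
be the least power of two above $4U$, and let $s_i=\max\{1,s_0/2^i\}$. The only
feasible points of $s_0\Z^V$ are constant, so $0$ is $s_0$-optimal.

For a feasible $\pi\in s\Z^V$, define $\textsc{Refine}(\pi,s)$ as follows. Run
\textsc{BoundedMinimize} on the terms $\phi\mapsto F_j(\pi+s\phi)$, where edge $e$
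allows the integers $x\in[-m,m]$ with $x_e(\pi)+sx\in I_e$, and return $\pi+s\phi$.
Suppose that this call succeeds. If $\pi$ is not $s$-optimal, then the output is
strictly better than $\pi$, by Theorem~\ref{thm:dca}(\ref{dca:local}). If $\pi$ is
$2s$-optimal or $s$-optimal, then the output is $s$-optimal, by
Theorem~\ref{thm:dca}(\ref{dca:prox}) and $|V|-1\le m$.

To avoid a union bound over the scales, we backtrack as in noisy binary
search~\cite{FRPU94}. Keep a stack $\pi^0,\dots,\pi^k$ that starts with $\pi^0=0$.
In each round, call $\textsc{Refine}(\pi^k,s_k)$. If the output is strictly better
than $\pi^k$, pop $\pi^k$. Otherwise push $\textsc{Refine}(\pi^k,s_{k+1})$.

Let $i$ be the largest index for which $\pi^i$ is $s_i$-optimal. Such an entry is
never popped, so $2i-k$ decreases by at most one in any round. With probability at
least $0.9$, all calls in the round succeed. In that case, either $i=k$ and both
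increase by one, or $i<k$ and $k$ decreases by one. Either way $2i-k$ increases by
one. By Azuma's inequality, after $O(\log U+\log m)$ rounds we have
$i\ge2i-k\ge\log_2s_0$ with high probability. The best point on the stack is then a
minimizer, and Lemma~\ref{lem:bounded} gives the running time.

To find the initial feasible point, apply the same algorithm with only the
constraints $|z_v|\le U$, which $0$ satisfies. The objective is the total violation
of the other constraints. It has the form~\eqref{eq:tension}, and its minimum is
zero exactly when the original constraints are feasible.
\end{proof}

We note that function values never enter the data structures of
Theorems~\ref{thm:cycle} and~\ref{thm:sparsifier}. They are used in the computations
on single terms, in the amounts shipped, in the sampling weights, and to compare
candidate points. Theorem~\ref{thm:main} also applies to set functions and to
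continuous problems.

\begin{corollary}
The following can be computed with high probability.
\begin{enumerate}
\item A minimizer of a sum of $m$ real-valued submodular set functions, each
depending on at most $r$ elements, in $m^{1+o(1)}\poly(r)$ time. This includes a
minimum $s$-$t$ cut of a directed graph with real capacities, in $m^{1+o(1)}$ time.
\item For problem~\eqref{eq:tension} over real variables, with convex costs
$\R\to\R$, and for $0<\delta\le1$: a point within $\delta$ of an exact minimizer in
every coordinate, in $m^{1+o(1)}\log(U/\delta)$ time. This includes isotonic
regression with arbitrary convex losses. It also includes the costs
$w_{uv}|z_v-z_u|^p$, with a bound that is independent of $p\ge1$ and of the weights
$w_{uv}\ge0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For the first part, minimize the sum of the Lov\'asz extensions subject to
$0\le z_v\le1$. For the second, let $s$ be the largest power of two that is at most
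$\delta/n$. After rescaling, Theorem~\ref{thm:main} finds a minimizer on the grid
$s\Z^n$. By Theorem~\ref{thm:dca}(\ref{dca:prox}), there are minimizers on the grids
of spacing $s/2,s/4,\dots$ that move each variable by at most $ns/2,ns/4,\dots$ in
turn. They converge to a feasible point within $ns\le\delta$ of the computed one.
The costs are continuous and the feasible dyadic points are dense in the feasible
set, so this limit is a minimizer.
\end{proof}

\end{document}
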